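\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,a4,amssymb,url,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{que}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\mk}{\mathfrak}
\newcommand{\g}{\mk{g}}
\newcommand{\h}{\mk{h}}
\newcommand{\mkc}{\mk{c}}
\newcommand{\mkf}{\mk{f}}
\newcommand{\mkj}{\mk{j}}
\newcommand{\mkk}{\mk{k}}
\newcommand{\mkl}{\mk{l}}
\newcommand{\mkn}{\mk{n}}
\newcommand{\mkv}{\mk{v}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Car}{\textnormal{Car}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
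\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Quasi-isometric nilpotent groups modulo the center]{Quasi-isometric nilpotent groups agree modulo the center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if two simply connected nilpotent Lie groups are quasi-isometric, then the adjoint group of each is a quotient of the other. Thus their Lie brackets can be placed on the same vector space so as to differ only by terms that are central for a prescribed one of them. No assumption is made on the groups.

If moreover the center of the associated Carnot-graded Lie algebra lies in degree at least three, the groups are isomorphic. The proof studies the filtrations of a Lie algebra that are compatible with the graph of a quasi-isometry.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about how much of a nilpotent Lie algebra can be read from the large-scale geometry of the corresponding group.

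\subsection{The quasi-isometric classification}

Let $G$ be a simply connected nilpotent real Lie group with Lie algebra $\g$. Write $(\g^{(i)})$ for the lower central series, $\g'=\g^{(2)}$, and $\Car(\g)=\bigoplus\g^{(i)}/\g^{(i+1)}$. By Pansu's theorems \cite{Pan1,Pan2}, the graded algebra $\Car(\g)$ is a quasi-isometry invariant of $G$.

Passing to $\Car(\g)$ erases the lower order terms of the bracket, and these terms have geometric effects. Cornulier \cite{Cor1} showed that a lattice in $G$ has systolic growth equivalent to its growth exactly when $\g\simeq\Car(\g)$. He also showed that its cohopfian properties are governed by the gradings of $\g$. The central conjecture in the subject is that no term is lost: {\em quasi-isometric simply connected nilpotent Lie groups are isomorphic} \cite[Conjecture 19.114]{Cor2}. For finitely generated nilpotent groups, it says that the real Malcev completion is a complete quasi-isometry invariant.

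The known invariants beyond $\Car(\g)$ are the Betti numbers (Shalom \cite{Sha}), the real cohomology algebra (Sauer \cite{Sau}, Gotfredsen--Kyed \cite{GK}, see also Antonelli--Young \cite{AY}), and the Dehn function, which separates some families with the same Carnot algebra \cite{LPT,GLP}. These are invariants computed from the bracket, and they do not give the bracket back.

\begin{rem}
The preprint \cite{Das} announces the conjecture, as a consequence of the same statement for integrable measure equivalence. That statement is incompatible with a theorem of Delabie, Llosa Isenrich and Tessera \cite{DLT}, by which nilpotent groups with the same Carnot algebra are always integrably measure equivalent. We therefore regard the conjecture as open.
\end{rem}

\subsection{Main results}

We recover the bracket up to central terms, for all groups. Write $Z(\h)=Z_1(\h)\subset Z_2(\h)\subset\cdots$ for the upper central series.

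\begin{thm}\label{main}
Let $G$ and $H$ be quasi-isometric simply connected nilpotent Lie groups, with Lie algebras $\g$ and $\h$.
\begin{enumerate}[(1)]
\item\label{m1} There is a surjective homomorphism $\g\to\h/(Z(\h)\cap\h^{(3)})$. In particular, $H/Z(H)$ is a quotient of $G$.
\item\label{m2} If $\Car(\h)$ has no nonzero central element of degree $1$ or $2$, then $G\simeq H$.
\end{enumerate}
\end{thm}

Since $\dim\g=\dim\h$, assertion (\ref{m1}) provides a linear isomorphism $\phi:\g\to\h$ with
\[[\phi X,\phi Y]-\phi[X,Y]\in Z(\h)\cap\h^{(3)}\qquad\text{for all }X,Y\in\g.\]
It applies to finitely generated nilpotent groups through their Malcev completions. The following is immediate; the first item also uses that $\dim\g^{(k)}=\dim\h^{(k)}$.

\begin{cor}
Let $G,H$ be as in Theorem \ref{main}.
\begin{itemize}
\item If $Z(\h)\cap\h^{(3)}\subset\h^{(k)}$, then $\g/\g^{(k)}\simeq\h/\h^{(k)}$.
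\item Every identity of $\g$ holds in $\h/Z(\h)$. In particular, the derived lengths of $G$ and $H$ differ by at most one.
\item $\dim Z_k(\g)\le\dim Z_{k+1}(\h)$ for all $k$.
\end{itemize}
\end{cor}

\begin{ex}
Let $H_0$ have nilpotency length $c\ge3$ and one-dimensional center, and let $A$ have nilpotency length at most $2$. Every $G$ quasi-isometric to $H_0\times A$ satisfies $G/G^{(c)}\simeq(H_0/Z(H_0))\times A$. This covers all filiform groups $H_0$, and the central products studied in \cite{LPT}.
\end{ex}

\subsection{The method}

As in \cite{Sha,Sau,AY}, a quasi-isometry gives a stationary flat $\h$-valued $1$-form $\omega$ on $G$. The mean of $\omega$ is not a homomorphism in general, because of the quadratic term in the Maurer--Cartan equation. We attach to $\omega$ two ideals $\mkk\subset\mkc$ of $\h$. The quasi-isometry is at bounded distance from a homomorphism modulo $\mkc$, and at subpolynomial distance modulo $\mkk$. An averaging argument corrects the mean into a homomorphism modulo $[\mkc,[\mkc,\mkk]]$. Most of the paper is the proof that this ideal is central.

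For this we enclose the graph of the quasi-isometry in anisotropic boxes, encoded by a filtration with real weights. If the fluctuations are smaller than the boxes by a power of the scale, we say that there is a {\em gap}. The fluctuations then satisfy linear equations, and we enlarge the boxes as much as possible. At a maximal filtration, a version of Mautner's phenomenon and the Liouville property of a heat operator force the triple brackets to vanish.

To obtain a gap we need a polynomial rate in Pansu's differentiability theorem. There is no such rate in general, as abelian and Heisenberg groups show. We prove that the directions responsible for this failure cannot generate an algebra of nilpotency length three.

Several tools come from earlier work. The division of Carnot groups into finite and infinite type goes back to Tanaka \cite{Tan}, and we use the criterion of Doubrov--Radko \cite{DR} (see also \cite{OW}). Xie \cite{Xie} and Kleiner--M\"uller--Xie \cite{KMX2} proved partial rigidity for exact maps of groups of infinite type, and the comparison of parallel cosets in \S\ref{infinite} is inspired by Xie's work. Extreme points of the set of mean differentials were used by Mukherjee--Samanta--Thandar \cite{MST} and by Burago \cite{Bur}. Here they replace a Caccioppoli inequality.

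\medskip\noindent{\bf Questions left open.}

The conjecture itself is not proved here. The argument stops at one place, the equality $2t=e$ in Lemma \ref{push}. It corresponds to a Heisenberg subgroup whose center is glued to a deep central direction of $H$. We do not know the answer to the following special case.

\begin{que}
Is the dimension of the center a quasi-isometry invariant of simply connected nilpotent Lie groups?
\end{que}

\medskip\noindent{\bf Organization of the paper.}

Section \ref{cocycle} introduces $\mkc$ and $\mkk$ and contains the averaging argument. Section \ref{adapted} studies filtrations and draws the consequences of a gap. Section \ref{first}, which uses only the conventions of Section \ref{adapted}, deals with the first layer. Section \ref{opening} produces the gap and proves Theorem \ref{main}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{The cocycle of a quasi-isometry}\label{cocycle}

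\subsection{Conventions}

We identify simply connected nilpotent Lie groups with their Lie algebras. Thus $ab$ is the Baker--Campbell--Hausdorff product and $t\mapsto tX$ is a one-parameter subgroup. Elements of a Lie algebra act on functions as left-invariant vector fields. We fix $s\ge3$ bounding the nilpotency lengths of $G$ and $H$.

In a free nilpotent Lie group, every element is a word in real multiples of the generators. Rescaling the generators yields the following.

\begin{enumerate}[(W1)]
\item For $0<\theta\le1$, the bracket $[X_1,[\dots,[X_m,X]]]$ is a word of bounded length in bounded multiples of $\theta X_1,\dots,\theta X_m$ and $\theta^{-m}X$.
\item A fixed Lie polynomial in $\tau_1Y_1,\dots,\tau_mY_m$ is a word of bounded length in bounded multiples of the $\tau_iY_i$.
\end{enumerate}

A compactly supported probability measure $m$ on such a group has a unique {\em barycenter} $b$, defined by $\int b^{-1}h\,dm(h)=0$. It is polynomial in the moments of $m$ and commutes with left translations; see \cite[\S5]{KMX1}.

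\subsection{The ideals $\mkc$ and $\mkk$}

Let $f:G\to H$ be a quasi-isometry. Replace $f(y)$ by the barycenter of the $f(ya)$, where $a$ has a fixed smooth compactly supported density. The maps $a\mapsto f(y)^{-1}f(ya)$ then form a relatively compact set in the $C^\infty$ topology. The group $G$ acts on its closure by $(xa)(b)=x(a)^{-1}x(ab)$. Let $\Omega$ be a minimal closed invariant subset and put $\alpha(x,a)=x(a)$. Then
\[\alpha(x,ab)=\alpha(x,a)\,\alpha(xa,b),\]
and the $\alpha(x,\cdot)$ are quasi-isometries with uniform constants. The derivative $\omega(x):\g\to\h$ of $\alpha(x,\cdot)$ at the origin satisfies $d\omega+\frac12[\omega,\omega]=0$, where $d$ is the differential along the orbits.

We may replace $\alpha$ by $v(x)^{-1}\alpha(x,a)v(xa)$, where $v:\Omega\to H$ is continuous together with all its derivatives along the orbits. Among all these cocycles, choose one, and an ideal $\mkc\subset\h$ {\em of minimal dimension}, such that $\alpha(x,\cdot)$ modulo $\mkc$ is a homomorphism $\phi_{\mkc}$ independent of $x$. This homomorphism is onto.

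Fix an ergodic invariant probability measure on $\Omega$, and write $\int$ for the integral. Modulo $[\h,\mkc]$, the mean $\phi_1=\int\omega$ is a homomorphism, and $u(x,a)=\phi_1(a)^{-1}\alpha(x,a)$ is an additive cocycle with values in $\mkc/[\h,\mkc]$ and mean zero.

Call a linear form $\lambda$ on $\mkc/[\h,\mkc]$ {\em slow} if $\lambda(u(x,a))=O((1+|a|)^\eps)$ for every $\eps>0$, uniformly in $x$. Here $|a|$ is the word length. It is enough that this hold after adding a homomorphism to $\lambda\circ u$, since taking means shows that this homomorphism is zero. Let $\mkk\subset\mkc$ be the common kernel of the slow forms. Then $[\h,\mkc]\subset\mkk$.

\subsection{Averaging}

The next lemma is a form of the vanishing of reduced cohomology used in \cite{Sha}.

\begin{lem}\label{reduced}
Let $E$ be a finite-dimensional nilpotent $\g$-module. Every closed $1$-form $\vartheta$ with coefficients in $E\otimes L^2(\Omega)$ and mean zero is an $L^2$-limit of exact forms. Hence, for an equivariant bilinear map $b:E\times E\to E_1$, the cochain $\int b(\vartheta,\vartheta)$ is a coboundary in $C^2(\g,E_1)$.
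\end{lem}
\begin{proof}
Let $0=\g_0\subset\g_1\subset\cdots$ be a full flag of ideals, and $X_j\in\g_{j+1}\smallsetminus\g_j$. The space of functions of mean zero is the sum of the invariant subspaces $\mathcal H_j$ of vectors fixed by $\g_j$ and orthogonal to those fixed by $\g_{j+1}$. On $\mathcal H_j$, the skew-adjoint operator $X_j$ is injective and commutes with $G$. On its spectral subspace $1/n\le|X_j|\le n$, the Lie derivative $L=d\iota_{X_j}+\iota_{X_j}d$ is the sum of $X_j$ and of a commuting nilpotent operator, so it is invertible. There a closed form $\vartheta$ equals $d\iota_{X_j}L^{-1}\vartheta$. Let $n\to\infty$.

Finally $\int b(d\zeta,\vartheta)=d\int b(\zeta,\vartheta)$, and the coboundaries form a closed subspace.
\end{proof}

\begin{prop}\label{average}
There is a surjective homomorphism $\g\to\h/[\mkc,[\mkc,\mkk]]$.
\end{prop}
\begin{proof}
We compute modulo $[\mkc,[\mkc,\mkk]]$. Then $[\mkc,\mkk]$, which contains $\mkc^{(3)}$, is central in $\mkc$, and $[\mkc',\mkk]=0$. Put $D=\omega-\phi_1$. It is $\mkc$-valued, of mean zero, and closed modulo $\mkc'$ for the differential twisted by $\phi_1$.

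The curvature $d\phi_1+\frac12[\phi_1,\phi_1]$ equals $-\frac12\int[D,D]$. By Lemma \ref{reduced} it is a coboundary in $C^2(\g,\mkc'/\mkc^{(3)})$. So there is $\eta:\g\to\mkc'$ such that the curvature $o$ of $\phi_2=\phi_1-\eta$ has values in $\mkc^{(3)}$. Now $\phi_2$ makes $\mkc$ a $\g$-module, and for the twisted differential
\begin{equation}\label{mc}
o+d\eta+dD+[\eta,D]+\tfrac12[D,D]=0.
\end{equation}
We claim that $\int[D,D]$ is a coboundary in $C^2(\g,\mkc')$. Granting this, the mean of (\ref{mc}) shows that $o=d\eta_1$ for some $\eta_1:\g\to\mkc'$. Since $\mkc'$ is abelian, $\phi=\phi_2-\eta_1$ is a homomorphism.

Let $\nu$ be $D$ modulo $\mkk$; it is the derivative of $u$ modulo $\mkk$. Let $m_r$ be a smooth probability density on the ball of radius $r$, whose right-invariant derivatives have $L^1$-norm $O(1/r)$. Put $u_r(x)=-\int_G u(x,a)m_r(a)\,da$ modulo $\mkk$. In sup norm, $u_r=O(r^\eps)$ and $\nu-du_r=O(r^{\eps-1})$. So $\nu=\sum_j dv_j$ with $v_j=O(2^{j\eps})$ and $dv_j=O(2^{j(\eps-1)})$, and
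\[N=\sum_j[v_j,dv_j]+2\sum_{j<k}[v_j,dv_k]\]
converges uniformly to a primitive of $[\nu,\nu]$. It has values in the trivial module $\mkc'/[\mkc,\mkk]$. By (\ref{mc}), the form $\vartheta=D+\frac12(N-\int N)$ is closed modulo $[\mkc,\mkk]$. So
$\int[\vartheta,\vartheta]=\int[D,D]+\int[N,\nu]$
is a coboundary by Lemma \ref{reduced}.

Next, $\int[N,\nu]$ is the limit of $\int[N,du_r]$. Up to a sign, a coboundary and an error tending to zero, the latter is $\int[u_r,[du_r,du_r]]$. This is a coboundary, because the Jacobi identity gives $d[v,[v,dv]]=\frac32[v,[dv,dv]]$. The claim follows.

If $\phi$ were not onto, some nonzero form $\lambda$ on $\h/\h'$ would satisfy $\int\lambda\omega=0$. By Lemma \ref{reduced}, $\|\lambda\alpha(\cdot,a)\|_2=o(r)$ for $|a|\le r$. Then some $\alpha(x,\cdot)$ would send half of the ball of radius $r$ into a slab of width $o(r)$ in a ball of radius $O(r)$. This contradicts the coarse preservation of volume.
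\end{proof}

\section{Adapted filtrations}\label{adapted}

\subsection{Definitions}\label{defs}

A {\em filtration} $\FF$ of a finite-dimensional space is given by a basis with real weights $\ge0$; the subspace $\FF_w$ is spanned by the vectors of weight $\ge w$. We write $\FF\subset\FF'$ if $\FF_w\subset\FF'_w$ for all $w$, and $t\FF$ for $\FF$ with the weights multiplied by $t$. The basis identifies the space with its associated graded space, and defines dilations $\delta_r$, equal to $r^w$ in weight $w$. A {\em Lie filtration} satisfies $[\FF_v,\FF_w]\subset\FF_{v+w}$.

Our quantities depend on a scale $r\to\infty$, on $x\in\Omega$, and on further parameters in Euclidean spaces. All estimates are uniform in $x$.
\begin{itemize}
\item A quantity is {\em moderate} if it is $O(r^\eps)$ for every $\eps>0$, for bounded parameters.
\item It is {\em negligible}, written $\equiv0$, if for some $\delta>0$ it is $O(r^{-\delta})$ for parameters of norm $\le r^\delta$.
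\item A distribution $T$ is {\em weakly negligible} if, for some $\delta>0$ and $k$, we have $\langle T,\varphi\rangle=O(r^{-\delta}\|\varphi\|_{C^k})$ for all $\varphi$ supported in the ball of radius $r^\delta$.
\end{itemize}
A {\em small power} is $r^{\delta'}$, with $\delta'>0$ small compared to the exponents already obtained. Our families obey exact scaling relations, so negligibility only has to be checked for bounded parameters. Weak negligibility is preserved by derivatives. For a Lie filtration, the group law conjugated by $\delta_r$ differs negligibly from that of the associated graded algebra.

Let $\mkl$ be a nilpotent Lie algebra with a surjection onto $\g$, of kernel $\mkv$, and with a cocycle $\hat\alpha:\Omega\times\g\to\mkl$ lifting the identity of $\g$. Elements of $\mkv$ are called {\em vertical}. We take for $\mkl$ either $\g\oplus\h$, or
\[\mkl_{\mkc}=\{(X,Y)\in\g\oplus\h:\ Y+\mkc=\phi_{\mkc}X\},\]
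or a quotient of one of these by a vertical ideal; in all cases $\hat\alpha(x,a)=(a,\alpha(x,a))$. We let $\mkl$ act on $\Omega$ through $\g$, and write $\hat\alpha(x,l)$ accordingly.

\begin{defn}
A Lie filtration $\FF$ of $\mkl$ is {\em adapted} if its image $\DD$ in $\g$ has positive weights and $\delta_r^{-1}\hat\alpha(x,\delta_ra)$ is moderate for $a\in\g$. We write $\CC=\FF\cap\mkv$.
\end{defn}

Let $\FF$ be adapted, use a basis containing one of $\mkv$, and put $\mkf=\bigoplus_{w>0}\gr_w\mkl$. The fluctuations are measured by
\[E(x,l)=l^{-1}\hat\alpha(x,l)\in\mkv,\qquad \xi_x(l)=\delta_r^{-1}E(x,\delta_rl)\in\gr\mkv\quad(l\in\mkf).\]
For a form $\beta$ on $\gr\mkv$ put $\xi^\beta=\beta\circ\xi$ and $\beta X=\beta\circ\ad X$. Forms and vectors are homogeneous unless they appear as group elements. If $\beta$ has weight $b$ and $X$ has weight $w$, then $\beta X$ has weight $b-w$.

Fix a graded $\mkf$-submodule $M\subset(\gr\mkv)^*$ that {\em vanishes on $[\gr\mkv,\gr\mkv]$}. We have $E(x,lm)=m^{-1}E(x,l)m\,E(xl,m)$. So for $\beta\in M$ of weight $b>0$,
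\begin{equation}\label{coc}
\xi^\beta_x(l_1\cdots l_k)\equiv\sum_i\beta\big(\Ad(l_{i+1}\cdots l_k)^{-1}\xi_{x_i}(l_i)\big),\qquad x_1=x,\quad x_{i+1}=x_i\delta_rl_i.
\end{equation}
Changing $r$ into $tr$ shows that, for bounded $l$ and $r^{-1/2}\le t\le r$,
\begin{equation}\label{holder}
|\xi^\beta_x(\delta_tl)|\le r^{o(1)}t^b.
\end{equation}
This also holds for $b=0$. By (\ref{coc}) and (\ref{holder}), for $b>0$ the function $\xi_x^\beta$ is H\"older up to negligible errors. So a finite difference of it is negligible as soon as it is weakly negligible.

Let $Y\in\mkf$ have weight $w<b$. Apply (\ref{coc}) to $l\cdot tY$ and divide by $t$, where $1/t$ is a small power. This gives
\begin{equation}\label{deriv}
Y\xi^\beta\equiv-\xi^{\beta Y}\quad\text{weakly.}
\end{equation}

\subsection{Polynomial directions}

Let $\beta\in M$ have positive weight and let $X\in\mkf$. We say that $\beta$ is {\em polynomial along $X$} if $X^k\xi^\beta$ is weakly negligible for some $k$.

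\begin{lem}\label{slope}
Let $\beta$, of weight $b>0$, be polynomial along $X$, of weight $w$.
\begin{enumerate}[(a)]
\item\label{sa} Every element of positive weight in the module generated by $\beta$ is polynomial along $X$.
\item\label{sb} If $b\ne w$ and $\beta X=0$, then $\xi_x^\beta(\tau X)\equiv0$.
\item\label{sc} If $b=w$, then $\xi_x^\beta(\tau X)\equiv\tau a(x)$, where $a$ is continuous, independent of $r$, and satisfies $a(xl)-a(x)=(\beta X)(E(x,l))$ for $l\in\FF_{>0}$.
\end{enumerate}
\end{lem}
\begin{proof}
(\ref{sa}) follows from (\ref{deriv}), because $X^{k+s}Y$ is a left multiple of $X^k$ in the enveloping algebra.

The function $\tau\mapsto\xi^\beta_x(\tau X)$ has negligible $k$-th differences, so it is negligibly close to a polynomial. By (\ref{holder}) for large and for small $\tau$, only a monomial of degree $b/w$ can survive. This settles the case $b<w$. If $b>w$ and $\beta X=0$, cut $\tau X$ into $m$ equal pieces, with $m$ a small power. Then (\ref{coc}) and (\ref{holder}) give the bound $r^{o(1)}m^{1-b/w}$.

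If $b=w$, the slope $a_r(x)$ changes negligibly when $r$ varies by a bounded factor. So it converges uniformly, at a polynomial rate. For the last formula apply (\ref{coc}) to the product of $\delta_r^{-1}l$, which is negligible, and $X$.
\end{proof}

\begin{lem}\label{ideal}
Suppose that $MX=0$ and that every element of $M$ of positive weight is polynomial along $X$. Then there is $c\in\gr\mkv$, of the same weight as $X$, with the following property. For $j$ in the ideal of $\mkf$ generated by $X+c$, and for $\beta\in M$ of positive weight, $\xi^\beta_x(j)\equiv0$.
\end{lem}
\begin{proof}
The slopes in Lemma \ref{slope}(\ref{sc}) are $G$-invariant, hence constant by minimality of $\Omega$. Choose $c$ such that $\beta(c)$ is the slope of $\beta$, for each $\beta\in M$ of that weight. Then $\xi^\beta_x(\tau(X+c))\equiv0$ for all $\beta\in M$ of positive weight.

Write an iterated bracket of $X+c$ as a word, using (W1) with $1/\theta$ a small power. All subwords act on $M$ as $1+O(\theta)$. For every letter, the components of $\xi$ of positive weight are bounded by a positive power of $\theta$, and those of weight zero are moderate. Now apply (\ref{coc}), first to this word and then to bounded products of such brackets.
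\end{proof}

\subsection{Enlarging a filtration}

Let $\gamma$ be a nonzero linear form on $\mkv$. Its {\em level} is the largest $e$ with $\gamma(\CC_e)\ne0$; it induces a form $\bar\gamma$ of weight $e$ on $\gr\mkv$. Let $M_\gamma$ be the module generated by $\bar\gamma$, and $K\subset\gr\mkv$ its annihilator. Let $\mkj$ be the largest ideal of $\mkl$ contained in $\Ker\gamma$, and let $\rho$ be the action of $\mkl$ on $\mkv/\mkj$.

\begin{defn}
Let $g>0$. An element $c\in\CC_w$ {\em has gap $g$} in weight $w$ if $\rho(c)\in\rho(\FF_{w+g})$. The filtration {\em has gap $g$ for $\gamma$} if this holds for all $w$ and all $c\in\CC_w$.
\end{defn}

\begin{lem}\label{raise}
Assume that $e>0$ and $[\gr\mkv,\gr\mkv]\subset K$.
\begin{enumerate}[(a)]
\item\label{ra} There is a graded ideal $J\subset\mkf$, with $J\cap\gr\mkv=K_{>0}$, such that $J+\gr\mkv$ contains every $X$ of weight $<e$ with $M_\gamma X=0$. For small $\delta>0$, multiplying the weights of $J$ by $1+\delta$ gives an adapted filtration $\FF^+$, in which $\gamma$ still has level $e$.
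\item\label{rb} Suppose moreover that $\rho(\mkl)=\rho(\FF_g)$, and that $\gr\mkv$ is spanned by $K$ and classes of elements with gap $g$. If $c\in\CC_w$ has gap $g$ and its class lies in $K_{>0}$, then $c$ has gap $g$ in weight $(1+\delta)w$ for $\FF^+$.
\end{enumerate}
\end{lem}
\begin{proof}
(\ref{ra}) If $M_\gamma X=0$ and $X$ has weight $<e$, then $\bar\gamma$ is polynomial along $X$ by (\ref{deriv}). So Lemmas \ref{slope}(\ref{sa}) and \ref{ideal} apply. Let $J$ be generated by $K_{>0}$ and the elements $X+c$, for $X$ in a basis of the space of such vectors. Then $M_\gamma J=0$, and $\xi^\beta\equiv0$ on $J$ for $\beta\in M_\gamma$ of positive weight. Since $\xi(c)=-c$ for vertical $c$, we get $J\cap\gr\mkv=K_{>0}$. Also $J$ is an ideal of $\gr\mkl$. So $\FF^+$, defined with a basis containing one of $J$, is a Lie filtration for small $\delta$. The level is unchanged because $\bar\gamma(K)=0$.

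An element of positive weight in the box of size $r$ of $\FF^+$ has the form $\delta_r(jl)$, where $l$ is bounded and $j\in J$ is bounded by a small power. By (\ref{coc}), the components of $\xi_x(jl)$ along $M_\gamma$ are moderate. The components along $K$ obey the required bound because $\FF^+\subset(1+\delta)\FF$. So $\FF^+$ is adapted.

(\ref{rb}) Write $\rho(c)=\rho(X)$ with $X\in\FF_{w+g}$. We may assume $\rho(c)\neq0$. Then $\gamma([l_1,[\dots,[l_k,c]]])\ne0$ for some $k\ge1$ and $l_i\in\FF_g$. So $w+kg\le e$. Equality is excluded because the class of $c$ is in $K$. Hence $w+g<e$.

If $c'\in\CC_b$ satisfies $\rho(c')=\rho(X')$ with $X'\in\FF_{b+g}$, then $[X,c']=-[X',c]$ modulo $\mkj$, and the class of $[X',c]$ lies in $K$. So the class of $X$ kills $M_\gamma$. By (\ref{ra}), the class of $X+a$ lies in $J$ for some $a\in\CC_{w+g}$, and we may choose $a$ with gap $g$. Then $\rho(c)=\rho(X+a)-\rho(a)$ lies in $\rho(\FF^+_{(1+\delta)(w+g)})$ for small $\delta$.
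\end{proof}

\subsection{Minimal filtrations}

Let $\DD$ be a Lie filtration of $\g$ with positive weights. The growth exponents of linear forms on the sets $\{\hat\alpha(x,\delta_ra):x\in\Omega,\ |a|\le1\}$ define a filtration of $\mkl$. The Lie filtration $\FF(\DD)$ that it generates is the smallest adapted filtration with image $\DD$. It increases with $\DD$, and $\FF(t\DD)=t\FF(\DD)$.

The next lemma is the only place where the minimality of $\mkc$ is used.

\begin{lem}\label{mautner}
Let $\mkl$ be a quotient of $\mkl_{\mkc}$, let $\FF=\FF(\DD)$, and suppose that $\gr\mkv$ is abelian. If a form $\beta$ of weight $b>0$ is polynomial along $X$, then $\beta X=0$.
\end{lem}
\begin{proof}
We use induction on $b$. Let $w$ be the weight of $X$, and suppose that $\lambda=\beta X$ is nonzero.

If $b=w$, then $\lambda$ is a form on $\mkv/\CC_{>0}$, and it is $\h$-invariant. Modulo $\Ker\lambda$, the subalgebra $\FF_{>0}$ is the graph of a homomorphism. By Lemma \ref{slope}(\ref{sc}), $\alpha$ differs from this homomorphism by the coboundary of a continuous function, which is then smooth along orbits. This contradicts the choice of $\mkc$.

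So $b>w$. Let $M_0$ be the module generated by the $\beta Y$, $Y\in\mkf$. By Lemma \ref{slope}(\ref{sa}) and induction, $M_0X=0$. Apply Lemma \ref{ideal} to $M_0$, and replace $X$ by $X+c$; this does not change $\lambda$. Let $J$ be the ideal generated by $X$. For $\mu\in M_0$ of positive weight, $\xi^\mu$ is negligible on $J$, and $Y\xi^\mu$ is weakly negligible for $Y\in J$.

We show that $\lambda$ is polynomial along every $X'\in\mkf$. Let $w'$ be the weight of $X'$.

Suppose $w+w'\le b$. For $Y\in J$, (\ref{deriv}) gives
\[X'Y\xi^\beta=[X',Y]\xi^\beta+YX'\xi^\beta\equiv[X',Y]\xi^\beta-Y\xi^{\beta X'}\equiv[X',Y]\xi^\beta .\]
Hence $X'^s\xi^\lambda\equiv-X'^sX\xi^\beta\equiv0$.

Suppose $w+w'>b$. The elements $Y_k=(\ad X')^kX$, $k\ge1$, have weight $>b$. On the subgroup generated by $X$ and the $Y_k$, the function $\xi^\beta$ is an additive cocycle up to negligible errors, because $\xi^\lambda\equiv0$ there. By subdivision, $\xi^\beta(\tau X)\equiv0$. Let $\tau$ be a small power and $j=\tau\Ad(X')X$. By (W2) and (\ref{holder}), $|\xi^\beta_x(j)|\le r^{o(1)}\tau^{b/(w+w')}$. Now compute $\xi^\beta_x$ on both sides of $X'\cdot\tau X=j\cdot X'$ by (\ref{coc}). This gives $\tau|\xi^\lambda_x(X')|\le r^{o(1)}\tau^{b/(w+w')}$, so $\xi_x^\lambda(X')\equiv0$. As $\lambda X'=0$, it follows that $X'\xi^\lambda\equiv0$.

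By induction, $\lambda$ is $\mkf$-invariant. By Lemma \ref{slope} and (\ref{coc}), $\xi^\lambda_x\equiv a$ for a homomorphism $a:\mkf\to\mathbf R$ of weight $b-w$, which equals $-\lambda$ on vertical elements. So $a$ takes negligible values on $\delta_r^{-1}\hat\alpha(x,\delta_rl)$. Choose a basis with one vertical vector outside $\Ker a$ and all the others inside, and slightly lower the weight of that vector. The result is an adapted filtration with image $\DD$, contradicting the minimality of $\FF$.
\end{proof}

\subsection{Consequence of a gap}

\begin{thm}\label{gapthm}
Let $\gamma$ be a linear form on $\h$. If some adapted filtration of $\g\oplus\h$ has a gap for $\gamma$, then $\gamma$ vanishes on $[\mkc,[\mkc,\mkk]]$.
\end{thm}
\begin{proof}
Let $e_0$ be the level and $g$ the gap. We may assume that $g$ is smaller than the weights of $\DD$.

We first note that a gap passes to minimal filtrations. Suppose that $\FF$ has gap $g$ and level $\le e_0$, and let $\DD'$ be generated by the $\DD_w$ for $w\le e_0$. Then $\FF_w=\FF(\DD')_w+\CC_w$ for $w\le e_0$, while $\rho(\FF_w)=0$ for $w>e_0$. Descending induction gives $\rho(\FF_w)=\rho(\FF(\DD')_w)$. Since $\FF(\DD')_{>0}\subset\mkl_{\mkc}$, the same holds after restriction to $\mkl_{\mkc}$.

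So we restrict $\gamma$ to $\mkc$, where we may assume it is nonzero, and work in $\mkl=\mkl_{\mkc}/\mkj$. There $\rho$ is the adjoint action on $\mkv$. Consider the filtrations $\DD$ with weights $\ge g$, generated in weights $\le e_0$, such that $\FF(\DD)$ has gap $g$ and level $\le e_0$. This set is nonempty. It contains the limit $\DD$ of any increasing sequence $(\DD_n)$, because $\FF(\DD_n)\subset\FF(\DD)\subset(1+\eps)\FF(\DD_n)$ for large $n$. Take a maximal element $\DD$. Let $\FF=\FF(\DD)$, and let $e$ be the level. Then $\gr\mkv$ is abelian, and $\CC_{>e}=0$ because it is an ideal in $\Ker\gamma$.

{\em Step 1: if $X\in\mkf$ has weight $<e$ and $\bar\gamma$ is polynomial along $X$, then $X$ is vertical.} Indeed $M_\gamma X=0$, by Lemmas \ref{slope}(\ref{sa}) and \ref{mautner}. Lemma \ref{raise} gives a filtration $\FF^+$ with gap $g$ and level $e$. If $X$ were not vertical, its image would be larger than $\DD$ in some weight $<e$.

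For $l\in\mkl$, let $f(l)\in[g,\infty]$ be the supremum of the $w$ with $\rho(l)\in\rho(\FF_w)$. If it is finite, then $\rho(l)=\rho(l_1)$ for some $l_1\in\FF_{f(l)}$, and the class of $l_1$ is not vertical because of the gap. By (\ref{deriv}) and Step 1,
\begin{equation}\label{active}
f(l)<e\quad\Longrightarrow\quad\gamma([l,\CC_{e-f(l)}])\ne0.
\end{equation}

{\em Step 2: for $c\in\mkv$ there is $l\in\mkl$ with $\gamma\circ\rho(c)^2=\gamma\circ\rho(l)$.} By linear algebra it suffices to check that $\gamma([c,[c,q]])=0$ whenever $q\in\mkv$ satisfies $\gamma([\mkl,q])=0$. For such $q$ we have $f(q)\ge e$ by (\ref{active}). So $f([c,q])>e$, which means that $[c,q]$ centralizes $\mkv$.

{\em Step 3: $f(c)\ge e/2$ for all $c\in\mkv$.} Suppose that $w=f(c)<e/2$, and take $l$ as in Step 2. Since $\rho(c)^2$ kills $\CC_{>e-2w}$, (\ref{active}) gives $f(l)\ge2w$. So there are $X\in\mkf$, non-vertical of weight $w$, and $Y\in\mkf$ of weight $2w$, with $\bar\gamma XX=\bar\gamma Y$. By (\ref{deriv}), the function $h=\xi^{\bar\gamma}_x$ satisfies
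\[(X^2+Y)h\equiv0\quad\text{weakly.}\]

Let $N$ be the free nilpotent group of length $s$ on $X,Y$, with weights $1,2$. The operator $L=X^2+Y$ is hypoelliptic on $N$, by H\"ormander's theorem \cite{Hor}. The closed graph theorem and scaling give, for each $k$, some $m$ such that
\[|X^kv(0)|\lesssim t^{-k}\|v\|_{C^0(B_t)}+t^m\|Lv\|_{C^m(B_t)}\qquad(t\ge1).\]
Apply this to $v(n)=\int_{\mkf}\varphi(l)h(ln)\,dl$, where $\varphi$ is a test function. By (\ref{holder}), $v$ grows polynomially, with degree at most $e/w$. Taking $k>e/w$ and $t$ a small power, we find that $X^kh$ is weakly negligible. This contradicts Step 1.

By Step 3, $[\mkv,[\mkv,\CC_{>0}]]\subset\CC_{>e}=0$. Finally, a form on $\mkv/\CC_{>0}$ is $\h$-invariant, and it is slow because $\FF$ is adapted and $\FF_{>0}/\CC_{>0}\simeq\g$. So $\CC_{>0}$ contains the image of $\mkk$.
\end{proof}

\section{The first layer}\label{first}

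\subsection{The flexible directions}\label{flex}

Put $V=\g/\g'$ and $V'=\h/\h'$. For a subspace $W\subset V$, let $N(W)$ be the free nilpotent group of length $s$ on $W$, with its Carnot dilations. A linear lift $W\to\g$ gives a homomorphism $N(W)\to G$. Put
\[p_x(l)=r^{-1}\alpha(x,\delta_rl)\bmod\h'\qquad(l\in N(W)).\]
This is a uniformly Lipschitz additive cocycle. Changing the lift, or moving $x$ by an element of length $O(r^{1-\delta})$, changes it negligibly.

Call a form $\lambda$ on $V'$ {\em rigid along $W$} if $\lambda\circ p_x$ is, on $W$, negligibly close to a linear form independent of $r$ and $x$. It suffices to check this on the lines spanned by a basis of $W$.

Put $W_0=V$ and $W_0'=V'$. Let $W'_{j+1}$ be the common kernel of the forms that are rigid along $W_j$, and let $W_{j+1}$ be the kernel of the resulting linear map $W_j\to V'/W'_{j+1}$. Both sequences decrease. By Pansu's theorem, a limit of rescalings of $\alpha(x,\cdot)$ has a differential at some point, and this is an isomorphism $A:\Car(\g)\to\Car(\h)$. It induces the above linear maps, so $AW_j=W'_j$ by induction.

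Let $W=W_m$ and $W'=W'_m$ be the stable values. Along $W$, the cocycle $p$ is negligible modulo $W'$, and
\begin{equation}\label{stable}
\text{every form that is rigid along $W$ vanishes on $W'$.}
\end{equation}

An {\em approximate cocycle} on $N(W)$, with values in a graded group with weights $\ge1$, is a moderate family of maps $\xi_x=\xi^r_x$, continuous in $x$, such that
\[\xi^r_x(\delta_tl)=\delta_t\xi_x^{tr}(l),\qquad \xi_x(ll')\equiv\xi_x(l)\,\xi_{x\delta_rl}(l').\]
Cut $X\in W$ into $n$ equal pieces, with $n$ a small power. The components of weight $b>1$ contribute $r^{o(1)}n^{1-b}$ in total. Hence
\begin{equation}\label{subdiv}
\xi_x(X)\equiv\prod_{i=1}^n\big(\text{component of weight $1$ of }\xi_{x_i}(X/n)\big).
\end{equation}
So, up to negligible errors, $\xi$ is determined by its component of weight $1$ and lies in the subalgebra that this component generates.

If $\mkn$ is a Carnot-graded algebra with first layer $W'$, we say that $p$ {\em lifts to $\mkn$} if some approximate cocycle $N(W)\to\mkn$ has first layer $\equiv p$. For instance, rescaling $\alpha$ lifts $p$ to the subalgebra $\mk{p}'$ of $\Car(\h)$ generated by $W'$.

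\begin{thm}\label{twostep}
If $p$ lifts to $\mkn$, then $\mkn$ has nilpotency length at most $2$.
\end{thm}

The proof occupies the rest of this section. We assume that $\mkn=\bigoplus\mkn_k$ has $\mkn_3\ne0$, and contradict (\ref{stable}). We abbreviate $x\delta_rl$ to $xl$, and use $|\cdot|$ for a Carnot--Carath\'eodory length.

\subsection{Reduction to bilipschitz maps}

Combining the two lifts, we may assume that $\mkn$ surjects onto $\mk{p}'$. Let $\mk{r}$ be the kernel of $N(W)\to\Car(\g)$. For $l\in\mk r$ we have $p_{xl}\equiv p_x$, hence $\xi_{xl}\equiv\xi_x$. So $\xi_x$ is multiplicative on $\mk r$ up to negligible errors.

Comparing $\xi_x(nl)\equiv n\xi_x(l)$ with the scaling bounds, we see that $\xi_x$ is negligibly close on $\mk r$ to a graded linear map. This map changes negligibly when $r$ varies by a bounded factor, so it converges at a polynomial rate. The limit is continuous and $G$-invariant, hence is a constant homomorphism $\psi:\mk r\to\mkn$. Since $\psi(ala^{-1})\equiv\xi_x(a)\psi(l)\xi_x(a)^{-1}$, its kernel is an ideal of $N(W)$. So $\xi_x$ descends, up to negligible errors, to $N(W)/\Ker\psi$.

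By (\ref{subdiv}), the limits of the $\xi^r_x$ as $r\to\infty$ are uniformly Lipschitz. They are injective: modulo $\mk r$ because $\alpha(x,\cdot)$ is a quasi-isometry, and on $\mk r/\Ker\psi$ by construction. By compactness and scaling, $\xi^r_x$ is uniformly bilipschitz at distances above $r^{-\delta}$. A Pansu differential of a limit is injective, and it is onto because $\dim W=\dim W'$. We use it to regard $\xi_x$ as a map $\mkn\to\mkn$.

Put $S=\{X\in\mkn_1:[X,\mkn_2]=0\}$, and let $J$ be the ideal generated by $S$. There are two cases.

\subsection{The case $[\mkn_1,[\mkn_1,S]]=0$}\label{finite}

Here $J=S+[\mkn_1,S]$. Let $\pi:\mkn\to\bar\mkn=\mkn/J$ be the projection; $\bar\mkn\ne0$. We show that $\pi p$ is negligibly close to a linear map, which contradicts (\ref{stable}).

\subsubsection{The linear system}
For $\zeta:\mkn\to\bar\mkn$, consider the equations
\begin{equation}\label{contact}
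X\zeta_k+[\pi X,\zeta_{k-1}]=0\qquad(X\in\mkn_1,\ k\ge2).
\end{equation}
They imply $Y\zeta_3=-[\pi Y,\zeta_1]$ for $Y\in\mkn_2$. No nonzero element of $\bar\mkn_1$ centralizes $\bar\mkn_2$, so this determines $\zeta_1$. For $X\in S$ we get $X\zeta_k=0$ for $k\ge2$, and then $X\zeta_1=0$ because $X$ commutes with $\mkn_2$. The same then follows for $X\in[\mkn_1,S]$. So the solutions descend to $\bar\mkn$, where they are the contact vector fields.

We use the following theorem \cite{Tan,DR}: if the complexified first layer of a Carnot-graded algebra contains no nonzero $X$ with $\ad X$ of rank $\le1$, then the space of polynomial contact vector fields is finite-dimensional. It applies to $\bar\mkn$, because such an $X$ would centralize $\bar\mkn_2$.

The polynomial solutions form the graded dual of the graded module presented by (\ref{contact}). So this module vanishes in large degrees. That is, all derivatives of $\zeta$ of high order are combinations of derivatives of the left-hand sides of (\ref{contact}). Taylor's formula and finite-dimensional linear algebra then give the following, where $\|\cdot\|_*$ is the norm dual to $C^k_c$ for a fixed large $k$.

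\begin{quote}
$(*)$ If the left-hand sides of (\ref{contact}) have $L^1$-norm $\le\eps$ on the unit ball, there is a polynomial solution $\zeta^0$ with $\|\zeta-\zeta^0\|_*\lesssim\eps$ on the half ball.
\end{quote}

\subsubsection{An extremal differential}
Each $N(W)$-invariant probability measure on $\Omega$ gives a mean horizontal gradient of $\pi p$. Choose an ergodic one for which this mean $A_0$ has maximal Hilbert--Schmidt norm. By the pointwise ergodic theorem \cite{Tem}, there is $x$ such that $\pi p^r_x\to A_0$ locally uniformly. Call such a point {\em good}. The set of good points is $G$-invariant, hence dense. Moreover $A_0$ is the product of $\pi$ and of a Pansu differential, so we may assume $A_0=\pi$. Let $\mathcal O$ be its orbit under the graded automorphisms of $\bar\mkn$.

Smooth $\pi\xi_x$ by barycenters at the inverse of a small power. This gives a map $\bar\xi\equiv\pi\xi_x$, with first layer $q$, such that $\nabla q$ is bounded and $\bar\xi^{-1}X\bar\xi\equiv Xq$ for $X\in\mkn_1$. Define
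\[\mathsf a(x,r)=\inf\|q-A-c\|_*,\qquad\mathsf e(x,r)=\inf\|q-A-c\|_2,\qquad\mathsf d(x,r)=\|\nabla q-A_0\|_2 .\]
The norms are on the unit ball, and the infima are over $A\in\mathcal O$ and constants $c$. Let $\mathsf v(x,r)$ be the norm of the average of $\nabla q-A_0$ against a fixed bump function, positive on the closed unit ball and supported in the double ball.

The values of $\nabla q$ are averages over larger and larger sets, so $|\nabla q|\le|A_0|+o(1)$. Hence $|\nabla q-A_0|^2\le2\langle A_0,A_0-\nabla q\rangle+o(1)$, and
\begin{equation}\label{cacc}
\mathsf d(x,r)^2\lesssim\mathsf v(x,r)+o(1).
\end{equation}

\begin{lem}\label{excess}
There are $C$ and $0<\delta<1/2$ with the following property. For small $\theta>0$ there is $C_\theta$ such that, up to adding $C_\theta r^{-\delta}$ on the right,
\begin{align}
\mathsf a(x,\theta r)&\le C\theta\,\mathsf a(x,r)+C_\theta\,\mathsf d(x,r)\,\mathsf e(x,r)\quad\text{if $\mathsf d(x,r)$ is small},\label{r1}\\
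\mathsf e(x,r)&\le C_\theta\,\mathsf a(x,2r)+C\theta\sup_{|l|\le1}\mathsf e(xl,\theta r),\label{r2}\\
\mathsf e(x,r)&\le C_\theta\,\mathsf a(x,2r)+C\theta\,\mathsf d(x,2r).\label{r3}
\end{align}
\end{lem}
\begin{proof}
Let $(A,c)$ be optimal for $\mathsf a$, and $u=q-A-c$. Then $\|u\|_2\lesssim\mathsf e\lesssim\mathsf d$ and $\|\nabla u\|_2\lesssim\mathsf d$. Put $\zeta(l)=A(l)^{-1}n\,\bar\xi(l)$, with $n\in\bar\mkn$ chosen layer by layer so that $\zeta_1=u$ and the other $\zeta_k$ have mean zero. Differentiating,
\[X\zeta+[AX,\zeta]\equiv\frac{\ad\zeta}{1-e^{-\ad\zeta}}Xu=Xu+O(|\zeta|\,|\nabla u|),\]
and the last term involves, in layer $k$, only $\zeta_1,\dots,\zeta_{k-1}$. Since $\nabla u$ is bounded, the Poincar\'e inequality gives $\|\zeta\|_2\lesssim\mathsf e$ by induction on the layer. So (\ref{contact}), with $A$ in place of $\pi$, holds up to $O(\mathsf{de})$ in $L^1$.

Let $\zeta^0$ be given by $(*)$. The polynomial $\zeta^0_1$ has size $O(\mathsf a+\mathsf{de})$, and its linear part is $TA$ for a graded derivation $T$ of $\bar\mkn$. Using $e^TA$ on the ball of radius $\theta$ proves (\ref{r1}).

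For (\ref{r2}) and (\ref{r3}), take the optimal $u$ on the double ball and convolve it on the right with a symmetric bump of radius $\theta$. The result is $O(C_\theta\mathsf a)$. The convolution fixes affine functions of the first layer, so the error is bounded by $C\theta\sup\mathsf e(xl,\theta r)$. By the Poincar\'e inequality it is also bounded by $C\theta\mathsf d$.
\end{proof}

\subsubsection{Iteration}
We use an absorption argument in the manner of Simon \cite{Sim}. Fix $\theta$ with $C\theta^{1/2}$ small. We shall then choose $\theta'$, $\eta$, $\eps$ small and $r_0$ large, in this order.

Let $x$ be good. In this paragraph $l\in N(W)$ is not rescaled. Put $R(l)=R+|l|/4$. If $R$ is large, then $\mathsf a,\mathsf e,\mathsf v\le\eps$ at $(xl,r)$ whenever $r\ge R(l)$. For $0<\sigma\le1$ put
\[r_\sigma(l)=\max(\sigma R(l),r_0),\qquad w(l,r)=(r/R(l))^\delta+(r_\sigma(l)/r)^\delta .\]

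Suppose that $\mathsf v\le\eta$ on the range $r\ge r_\sigma(l)$. By (\ref{cacc}), $\mathsf d\lesssim\sqrt\eta$ there. Let $\mathsf A$ and $\mathsf E$ be the suprema of $\mathsf a/w$ and $\mathsf e/w$ on this range; they are finite. Use (\ref{r1}) for $\mathsf a$. For $\mathsf e$, use (\ref{r2}) when $\theta r\ge4r_\sigma(l)$, and otherwise (\ref{r3}) with $\theta'$. We get
\[\mathsf A\le\tfrac12\mathsf A+C'(\sqrt\eta\,\mathsf E+\eps),\qquad \mathsf E\le\tfrac12\mathsf E+C'_{\theta'}(\mathsf A+\eps)+C'\theta'\sqrt\eta .\]
Hence $\mathsf A\lesssim\eps+\theta'\eta$.

The optimal maps $A$ at consecutive dyadic scales differ by $O(\mathsf a+r^{-\delta})$, and the sum of $w$ over the dyadic scales between $r_\sigma(l)$ and $R(l)$ is bounded. So $\mathsf v\lesssim\eps+\theta'\eta$ on the range. For suitable choices, this gives $\mathsf v\le\eta/2$.

As $\mathsf v$ is uniformly continuous in $\log r$, up to negligible errors, the hypothesis persists when $\sigma$ is multiplied by a fixed factor less than $1$. It holds for $\sigma=1$, hence for all $\sigma$. Let $\sigma\to0$ and then $R\to\infty$. We obtain $\mathsf e(x,r)=O(r^{-\delta})$, with a constant independent of the good point $x$. Summing over scales, $\pi p_x\equiv A_0$ uniformly for good $x$. By density this holds on all of $\Omega$, which ends the first case.

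\subsection{The case $[\mkn_1,[\mkn_1,S]]\neq0$}\label{infinite}

Let $B$ denote Euclidean unit balls. A symmetric convex body $F\subset\mkn_1$ defines a Carnot--Carath\'eodory length $|\cdot|_F$ on $\mkn$.

\begin{lem}\label{box}
There is $\kappa>0$ such that, for all large $r$, there is a symmetric convex body $F$ containing $F_0=(B\cap S)\cup r^{-\kappa}B$ with two properties. First, $[F,[F,F]]\subset r^{-3\kappa/2}B$. Second, for $X\in F$, the element $\xi_x(X)$ is negligibly close to an element of bounded $F$-length.
\end{lem}
\begin{proof}
Let $d=\dim\mkn_1$, let $L_1$ exceed the Lipschitz constants by $1$, and put $L=2dL_1+2$. Call a basis $(X_i)$ of $\mkn_1$, with $F=\operatorname{conv}(\pm X_i)$, {\em $t$-admissible} if $F_0\subset F$ and
\[|\xi_x(tX_i)|_F\le(L+\log t/\log r)\,t\qquad\text{for all $x$ and $i$.}\]
A multiple of an orthonormal basis is admissible. So we only consider bodies of bounded volume, which lie in $O(r^{d\kappa})B$. For small $\kappa$ and $r^{-1/2}\le t\le1$, a $t$-admissible basis is $2t$-admissible, since the logarithmic term absorbs the errors. If $t\le r^{-1/4}$, admissibility implies the second property.

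Suppose that the lemma fails along a sequence with $\kappa\to0$ and $r^\kappa\to\infty$. All limits below are along one ultrafilter. The infimum $v(t)$ of the admissible volumes decreases along dyadic $t$, and $r^{-d\kappa}\lesssim v(t)\lesssim1$. So there are dyadic $t<t'$ in $[r^{-1/2},r^{-1/4}]$ with $t'/t\to\infty$ and $v(t')\ge v(t)/2$. Take a $t$-admissible $F$ of volume $\le2v(t)$.

Use its basis as coordinates on $\mkn_1$, and write $\mkn$ as a quotient of the free algebra. The ideals of relations converge, and define a Carnot-graded algebra $\mkn^\infty$. The maps $\xi_x$, rescaled by $t'$, converge for any choice of base points to Lipschitz maps of $\mkn^\infty$. Let $\mathcal A$ be the bounded set of all their Pansu differentials. It has two properties.

First, its elements are automorphisms. Indeed $\xi_x$ is bilipschitz down to distances much smaller than the axes of $t'F$. So it cannot send a small $F$-ball into a set of much smaller volume.

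Second, each element is a limit of linear maps of $\mkn_1$ whose Euclidean norm is $\le L_1$. For these take the gradient of $p_x$, averaged against smooth bumps supported in small $F$-balls.

Order the principal axes of $F$ by their order of magnitude. By the second property, the span of the axes of size $O(\sigma)$ is $\mathcal A$-invariant in the limit, for every sequence $\sigma$. Moreover $\mathcal A$ has norm $\le L_1$ on the successive quotients. So $\mathcal A$ has norm $\le2L_1$ for some norm $\|\cdot\|$ on $\mkn_1^\infty$.

Let $U_0\subset U_1$ be the spans of the axes of size $O(r^{-\kappa})$ and $O(1)$. Let $S^\infty$ be the centralizer of $\mkn_2^\infty$ in $\mkn_1^\infty$. The subspace $U=U_0+(S^\infty\cap U_1)$ is $\mathcal A$-invariant and contains the limit of $F_0$. Suppose that it is proper. For large $T_1$, the unit ball of
\[\max(\|X\|/T_1,\ T_2\|X\bmod U\|)\]
contains the limit of $F_0$ in its interior. Its volume tends to $0$ as $T_2\to\infty$, and $\mathcal A$ still has norm $\le2L_1$. An Auerbach basis for this norm, multiplied by $d$, is then $t'$-admissible, with volume less than $v(t)/2$. This is a contradiction.

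So $U=\mkn_1^\infty$. Triple brackets with two entries in $S^\infty$ vanish. Hence $\mkn_3^\infty$ is spanned by brackets with two entries in $U_0$ and one in $U_1$. This means that $[F,[F,F]]\subset O(r^{-2\kappa})B$, so the lemma did not fail along the sequence.
\end{proof}

Let $\mk y$ be the space of central elements of $\mkn_2$. We read values of $\xi$ modulo $\mk y+\mkn^{(4)}$, and $\beta$ denotes a form on $\mkn_2/\mk y$. Such forms are spanned by the $\gamma\circ\ad X$ with $\gamma\in\mkn_3^*$. Since $B\subset r^\kappa F$, triple brackets with two entries in $F$ and one in $B$ are negligible. In particular $\beta(\xi_x(X))\equiv0$ for $X\in S$.

Write $j\in J$ as a word by (W1), with long letters in $S$ and $1/\theta$ a small power. Then $\xi_x(j)$ is $O(\theta)$, plus brackets having an entry in $F$, with coefficients bounded by a power of $1/\theta$. Therefore, for all $x,x'$ and all $j,j'\in J$,
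\begin{equation}\label{commute}
\text{the components of $\xi_x(j)$ and of $\xi_{x'}(j')$ have negligible brackets.}
\end{equation}
So $\xi$ is an additive cocycle on $J$, up to negligible errors. The difference $p_{xj}(l)-p_x(l)$ is a difference of values of $p$ on $J$, so it also obeys (\ref{commute}).

Let $|l|\le\eta$, with $1/\eta$ a small power. The cocycle identity for $ljl^{-1}$ now gives
\begin{equation}\label{conj}
\xi_x(ljl^{-1})_k=\xi_{xl}(j)_k+[p_x(l),\xi_{xl}(j)_{k-1}]+O(\eta^2)\qquad(k=2,3).
\end{equation}
Limits of $\xi$ are bilipschitz homeomorphisms. Hence the $p_x(l)/\eta$ fill, up to $o(1)$, a ball of fixed radius.

Take first $j=Y\in J\cap\mk y$. Additivity and subdivision give $\xi_x(Y)_3\equiv0$. Then (\ref{conj}) shows that $[p_x(l),\xi_x(Y)_2]=O(\eta^2)$ for all $|l|\le\eta$. Hence $\beta(\xi_x(Y))\equiv0$.

Take next $j=X\in S\cap B$, with a new value of $\eta$. Let $\varphi$ be a smooth probability density on $J$, of radius $\eta^\eps$ with $\eps$ small. Put $b(j)=\int\varphi(y)\beta(\xi_x(yj))\,dy$. Apply (\ref{conj}) at the points $xy$ and average. Since $p_{xyl}(X)-p_x(X)$ is bounded by a positive power of $\eta$, we get
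\[b(lXl^{-1})-b(X)=\beta([p_x(l),p_x(X)])+O(\eta^{1+\delta}).\]
The $C^2$-norm of $b$ is a small power of $1/\eta$, and $lXl^{-1}=X+[l_1,X]+O(\eta^2)$. Moreover, by the previous paragraph, the derivative of $b$ along $J\cap\mk y$ is negligible. Hence
\begin{equation}\label{relation}
\beta([p_x(l),p_x(X)])=\mu(l_1)+O(\eta^{1+\delta})\qquad(|l|\le\eta),
\end{equation}
where $\mu$ belongs to the fixed space $\Lambda\subset\mkn_1^*$ spanned by the $\beta\circ\ad X$, $X\in S$. By the assumption of this case, $\Lambda\neq0$. By (\ref{commute}), we may also replace $p_x(X)$ by $p_{xy}(X)$ in (\ref{relation}), for bounded $y$ in the subgroup $\langle S\rangle$.

Every limit of $\xi$ maps $\langle S\rangle$ injectively into itself, because automorphisms preserve $S$. So in every limit the vectors $p_{xy}(X)$ span $S$. We can thus select $\dim\Lambda$ relations (\ref{relation}) whose left-hand forms are uniformly independent. Their right-hand sides then form a basis of $\Lambda$, again uniformly.

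Fix a nonzero $\mu_0\in\Lambda$, and pass to the scale $\eta r$. For all $x$ and large $r$ we obtain a bounded form $\lambda_{x,r}$ with $\lambda_{x,r}\circ p_x\equiv\mu_0$. It changes negligibly when $r$ varies by a bounded factor. So it converges at a polynomial rate, and the limit is continuous and $G$-invariant, hence constant. This limit is rigid along $W$ and nonzero on $W'$. This contradicts (\ref{stable}) and proves Theorem \ref{twostep}.\qed

\section{Opening a gap}\label{opening}

In this section $\mkl=\g\oplus\h$ and $\mkv=\h$.

\subsection{The initial filtration}

Choose a basis $(X_i)$ of $V$ adapted to the flag $(W_j)$, and give the weight $w_j=1+3^j\kappa$ to the vectors for which $j\le m$ is maximal with $X_i\in W_j$. Here $\kappa>0$ is small. Put $t_0=w_m$. Lifts of the $X_i$ and of the $AX_i$ generate Lie filtrations $\DD$ of $\g$ and $\DD'$ of $\h$. These refine the lower central series, so $A$ induces an isomorphism $\gr\g\to\gr\h$.

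Let $P$ be the ideal of $\gr\h$ generated by $W'$. Let $\mk s\subset\gr\g\oplus\gr\h$ be the sum of $P$ and of the graph of $A$; it is a subalgebra.

We claim that $\delta_r^{-1}\hat\alpha(x,\delta_ra)$ is bounded and negligibly close to $\mk s$. By (W2) it suffices to treat $\delta_ra=\tau X_i$, with $X_i$ of weight $w_j$ and $|\tau|\le r^{w_j}$. Apply (\ref{subdiv}) to the Carnot rescaling of $\alpha$ at scale $\tau$. Up to errors $O(\tau^{k-\delta})$ in degree $k$, it writes $\alpha(x,\tau X_i)$ as a product of elements $\frac\tau n(AX_i+Y)$, with $Y\in W'_{j+1}$ bounded. The errors are negligible if $\kappa$ is small compared to $\delta$. If $j<m$, every term involving some $Y$ gains a factor $r^{w_j-w_{j+1}}$. If $j=m$, these terms lie in $P$. This proves the claim.

Let $\h_1\supset\h'$ be the complement of $W'$ given by our basis. Choose a vertical complement of $\mk s$, lifted inside $\h_1$, and lower its weights by a small $g>0$. By the claim, the result is an adapted filtration $\FF^0$, and its projection to $\h$ is $\DD'$. If $W=0$, it has gap $g$ for every $\gamma$.

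\begin{lem}\label{factor}
$P=W'\oplus[W',W']$.
\end{lem}
\begin{proof}
Suppose that $W'$ does not generate $P$ as an algebra. The module $P/[P,P]$ is a quotient of $\gr\mkv$, and it is generated by $W'$. So there is a form $\beta$ on it, of weight $>t_0$, whose module contains a nonzero form $\lambda$ on $W'$. For $X\in W$, the element $(X,0)\in\mk s$ has weight $t_0$ and acts trivially on $P$. By (\ref{deriv}), $\beta$ is polynomial along it. By Lemma \ref{slope}, $\lambda$ is rigid along $W$, contradicting (\ref{stable}).

So $P\simeq\mk p'$, and Theorem \ref{twostep} applies.
\end{proof}

\subsection{Raising the flexible directions}

Assume $W\ne0$. Let $\gamma$ be a nonzero linear form on $\h$, with $\mkj$, $\rho$ and $K$ as before. For $t\ge t_0$, a {\em $t$-filtration} is an adapted filtration with $\FF^0\subset\FF\subset(t/t_0)\FF^0$ such that:
\begin{enumerate}[(i)]
\item\label{ti} $\FF_t$ contains a lift $U$ of $W$ with $\rho(U)=0$, and $\CC_t$ contains a lift $U'$ of $W'$;
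\item\label{tii} every $c\in\CC_w\cap\h_1$ has gap $g$, possibly after subtracting an element of $[U',U']$ if $w\le2t$.
\end{enumerate}
Condition (\ref{tii}) does not depend on the choice of $U'$, since two choices differ by elements of $\CC_t\cap\h_1$, which have gap $g$. By Lemma \ref{factor}, $\FF^0$ is a $t_0$-filtration. An increasing limit of $t_n$-filtrations is a $t$-filtration, where $t=\lim t_n$. If $t$ is at least the level $e$, then $\rho(U')=0$, so $\FF$ has gap $g$ for $\gamma$.

\begin{lem}\label{push}
Let $\FF$ be a $t$-filtration of level $e$, with $t<e$ and $2t\ne e$. For small $\delta>0$, it is contained in a $(1+\delta)t$-filtration of level $e$.
\end{lem}
\begin{proof}
Let $\mk q$ be the graded algebra of $\h/\mkj$ for the filtration $\CC$. By (\ref{tii}), it is spanned by central elements and by the subalgebra generated by $U'$.

Use $U$ to map $N(W)$ to $\mkl$. Since $\rho(U)=0$, the function $E$ is a cocycle on $N(W)$ modulo $\mkj$. After rescaling, and dividing the weights by $t$, it gives an approximate cocycle with values in $\mk q$ modulo its central elements of weight $\le t$. Its first layer is the image of $p$. Combining it with the lift of $p$ to $\mk p'$, and using (\ref{subdiv}) and Theorem \ref{twostep}, we find that $[U',[U',U']]=0$ in $\mk q$.

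So $[\mk q,\mk q]$ is a submodule concentrated in weight $2t\ne e$. Hence $[\gr\mkv,\gr\mkv]\subset K$.

The elements of $U$ kill $M_\gamma$ and have weight $t<e$. By (\ref{deriv}) and Lemma \ref{slope}, each form of weight $t$ in $M_\gamma$ has a constant slope along them. By (\ref{stable}), $M_\gamma$ therefore contains no nonzero form on $W'$. In other words, $K_t$ projects onto $W'$. So we may choose $U'$ with classes in $K$.

Now both parts of Lemma \ref{raise} apply; let $\FF^+$ be the result. It has $U'$ in weight $(1+\delta)t$. It satisfies (\ref{tii}) by Lemma \ref{raise}(\ref{rb}), applied after subtracting an element of $[U',U']$ where needed.

Finally let $X\in U$. Then $X+c\in\FF^+_{(1+\delta)t}$ for some $c\in\CC_t\cap\h_1$, and $\rho(c)=\rho(Y)$ for some $Y\in\FF_{t+g}$. The projection of $Y$ to $\g$ lies in $\g'$. So the elements $X+c-Y$ form a lift of $W$ as required in (\ref{ti}).
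\end{proof}

\subsection{Proof of Theorem \ref{main}}

If $W=0$, then $\FF^0$ has a gap for every $\gamma$. Theorem \ref{gapthm} gives $[\mkc,[\mkc,\mkk]]=0$. Proposition \ref{average} then gives a surjective homomorphism $\g\to\h$, which is an isomorphism because the dimensions agree.

\begin{proof}[Proof of (\ref{m1})]
We may assume $W\ne0$. Let $\gamma$ be a nonzero form on $\h$, of level $e$ for $\FF^0$. If $2t_0<e$, take a maximal element among the $t$-filtrations of level $e$ with $2t\le e$. By Lemma \ref{push} it has $2t=e$. So in all cases there is a $t$-filtration of level $e$ with $2t\ge e$.

Let $Y\in\h$, and suppose that $\gamma_1=\gamma\circ\ad Y$ is nonzero. The ideal $\mkj$ of $\gamma_1$ contains that of $\gamma$. So the same filtration is a $t$-filtration for $\gamma_1$, of level $e_1<e\le2t$. The excluded equality of Lemma \ref{push} can no longer occur as $t$ increases. By that lemma and maximality again, we reach a $t$-filtration for $\gamma_1$ with $t\ge e_1$. It has a gap for $\gamma_1$.

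By Theorem \ref{gapthm}, $\gamma\circ\ad Y$ vanishes on $[\mkc,[\mkc,\mkk]]$, for all $\gamma$ and $Y$. Hence $[\mkc,[\mkc,\mkk]]\subset Z(\h)\cap\h^{(3)}$, and Proposition \ref{average} concludes.
\end{proof}

\begin{proof}[Proof of (\ref{m2})]
We show that $W=0$. Work in $\Car(\h)$. Let $X\in V'$ have weight $w_j<w_m$, and let $Y\in W'$. By Lemma \ref{factor}, $[X,Y]$ is a combination of brackets of two generators of total weight $>w_j+w_m$. By the choice of the weights, one of these generators lies in $W'$ and the other has weight $>w_j$. Descending induction on $j$ gives $[V',W']\subset[W',W']$.

Since $[W',[W',W']]=0$, the Jacobi identity shows that $[W',W']$ is central. By hypothesis it is zero. Then $W'$ is central, so it is zero as well.
\end{proof}

\begin{thebibliography}{KMX2}
\bibitem[Bur]{Bur} D. Burago. Quasi-isometric lattices that are not bi-Lipschitz equivalent. ArXiv:2611.39122.
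\end{thebibliography}

\end{document}
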